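# A counterexample to the norm principle for reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the norm principle for connected reductive groups, studied by Gille, Merkurjev and Barquero, is false in general. It fails for groups of type $D_n$, for every even $n\ge 4$ and in every characteristic other than 2. It fails already for a quadratic extension and a character $G\to\mathbb G_m$. The smallest example is explicit and is defined over a field of transcendence degree 4 over $\mathbb Q$.

## 1. Introduction

Let $\chi\colon G\to T$ be a homomorphism from a connected reductive group to a torus over a field $F$, and let $L/F$ be a finite separable extension. The *norm principle* is the inclusion
$$N_{L/F}\bigl(\chi(G(L))\bigr)\subset\chi(G(F)).\tag{1}$$
It generalizes the theorems of Scharlau on similarity factors and of Knebusch on spinor norms.

There is also a cohomological form. Let $G$ be an adjoint semisimple group with simply connected cover $\tilde G$. Let $\mu$ be the center of $\tilde G$, and let $\partial$ be the connecting homomorphism $G(-)\to H^1(-,\mu)$. The principle then reads
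$$\operatorname{cor}_{L/F}\bigl(\partial G(L)\bigr)\subset\partial G(F).\tag{2}$$
If $T'$ is a quasi-trivial torus containing $\mu$, then (2) is equivalent to (1) for $(\tilde G\times T')/\mu\to T'/\mu$ [BCM, Lemma 2.1].

### Previous results

Whether the norm principle holds for all connected reductive groups has been an open question; see [BCM, §1] and [So, §1]. The known results are all positive.

- Gille [G1, G2] and Merkurjev [M] proved it for R-trivial elements. Gille [G2] proved it over number fields.
- Barquero and Merkurjev [BM] proved it when the Dynkin diagram has no component $D_n$ ($n\ge4$), $E_6$ or $E_7$.
- Bhaskhar [B] reduced the non-trialitarian case of type $D_n$ to the vanishing of a scalar modulo spinor norms.
- Bhaskhar, Chernousov and Merkurjev [BCM] showed that, for groups of quadratic forms, it lifts from residue fields to complete discretely valued fields. Soofiani [So] did the same for skew-hermitian forms over quaternion algebras.
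- In September 2026, Scavia [Sc] proved it for all groups of type $D_n$ that come from quadratic forms, in characteristic not 2.

### New results

We answer the general question in the negative.

**Theorem 1.** *Let $\kappa$ be a field of characteristic not 2 and let $n\ge4$ be even. There exist a finitely generated extension $F/\kappa$, a quadratic extension $L/F$, and a central simple $F$-algebra $A$ of degree $2n$ and index $4$ with an orthogonal involution $\sigma$ of trivial discriminant, such that:*

*(a) the inclusion (2) fails for $\mathrm{PGO}^+(A,\sigma)$;*

*(b) the inclusion (1) fails for the abelianization map of the extended Clifford group $\Omega(A,\sigma)$;*

*(c) the inclusion (1) fails for a character $G'\to\mathbb G_m$ of a connected reductive $F$-group $G'$ of type $D_n$.*

*For $\kappa=\mathbb Q$ and $n=4$ one can take $F=k(t,s)$ and $L=F(\sqrt x)$, where $k$ is the function field of the surface*
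$$X^2-xY^2=x^4-12x^2+4 .$$

**Theorem 2.** *Let $\kappa$ be as above. For each of the types ${}^2D_n$ ($n\ge4$ even), ${}^3D_4$ and ${}^6D_4$, there is an adjoint group of that type over a finitely generated extension of $\kappa$ for which (2) fails over a quadratic extension.*

By [BM], semisimple rank 4 is the smallest possible. By [Sc], the algebra $A$ cannot be split. We do not decide the types $D_n$ with $n\ge5$ odd, $E_6$ and $E_7$, and we do not treat characteristic 2.

### Method

Dolphin and Quéguiner-Mathieu [DQ] study algebras of degree 4 with involution over the function field of a conic. They control the coincidences that the conic creates by means of the common slot lemma. A similar combination appears here, in a situation in which the common slot does not descend.

We pass to the function field $k$ of a conic in order to place two involutions on the same algebra of degree 4. Over a quadratic extension $K/k$, this gives an isomorphism of quaternion algebras $(a_1,p_1)\simeq(a_2,p_2)$ with $p_1,p_2\in k$. By the common slot lemma, $p_1p_2$ is a product of norms from $K(\sqrt{a_1})$ and $K(\sqrt{a_2})$ to $K$. In §3 we prove a reciprocity law which shows that $p_1p_2$ is *not* a product of norms from these fields to $k$.

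Over $L$, each of the two involutions has an improper similitude, and the two multipliers agree. Their orthogonal sum therefore has a proper similitude (§4). The norm principle for this similitude would force the factorization excluded by the reciprocity law (§§5–6).

The valuation argument in §5 is of the classical Springer type. Generic orthogonal sums, whose similitudes are analyzed block by block, were used for another purpose by Quéguiner-Mathieu and Tignol [QT].

## 2. Preliminaries

We follow the notation of [KMRT]. Let $\sigma$ be an orthogonal involution on a central simple algebra $A$ of degree $2n$. A similitude $g$ with multiplier $\lambda=\sigma(g)g$ is *proper* if $\operatorname{Nrd}(g)=\lambda^n$. The discriminant of $\sigma$ is the square class of $(-1)^n\operatorname{Nrd}(H)$, for any invertible $H$ with $\sigma(H)=-H$. The spinor norm $\operatorname{Sn}$ is the connecting map of
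$$1\to\mu_2\to\mathrm{Spin}(A,\sigma)\to\mathrm O^+(A,\sigma)\to1 .$$

We use two standard facts.

**Witt's theorem** [GS, §5.4]. If $M'$ is the function field of the conic of a quaternion algebra over a field $M$, then the kernel of $\operatorname{Br}M\to\operatorname{Br}M'$ is generated by the class of that algebra.

**Zassenhaus' formula.** If $r$ is a proper isometry and $1+r$ is invertible, then
$$\operatorname{Sn}(r)=\operatorname{Nrd}\Bigl(\frac{1+r}2\Bigr)\quad\text{modulo squares}.\tag{3}$$
For split $A$ this is in [Z]. The general case follows by extending scalars to the function field of the Severi–Brauer variety of $A$, since this extension is injective on square classes.

### The constants

Let $k_0$ be a field of characteristic not 2. Let $u,e\in k_0^\times$, and suppose that $\delta=1+u^2$ is not a square. Put $\omega=\sqrt\delta$ and $K_0=k_0(\omega)$, and write $z\mapsto z'$ for the conjugation of $K_0/k_0$. Define
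$$a_1=e(\delta+\omega),\quad c_1=eu\omega,\qquad a_2=\delta+\omega,\quad c_2=u\omega .$$
For $i=1,2$ we have
$$a_i\ne a_i',\qquad c_i'=-c_i,\qquad a_ia_i'=c_i^2\in\delta k_0^{\times2}.\tag{4}$$
Let $x$ be a variable, and put
$$p_i=(x-a_i)(x-a_i')\in k_0[x],\qquad P_i=K_0(\sqrt{a_i}).$$
By (4), $a_i$ is not a square in $K_0$, and $P_i/k_0$ is cyclic of degree 4. A generator of its Galois group sends $\sqrt{a_i}$ to $c_i/\sqrt{a_i}$, and the square of this generator sends $\sqrt{a_i}$ to $-\sqrt{a_i}$.

We assume:

> **(H)** Neither $a_2$ nor $p_2(a_1)$ is a square in $P_1$.

In particular $p_2(a_1)\neq0$, so $xp_1p_2$ is a separable polynomial. Here are two ways to satisfy (H).

1. Take $k_0=\mathbb Q$, $u=1$, $e=-1$. Then $p_1=x^2+4x+2$ and $p_2=x^2-4x+2$, so $p_1p_2=x^4-12x^2+4$. Both $a_2=-a_1$ and $p_2(a_1)=-8a_1$ lie in $-P_1^{\times2}$. The only quadratic subfield of $P_1$ is $\mathbb Q(\sqrt2)$, so $-1$ is not a square in $P_1$.

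2. Take $k_0=\kappa(u,e)$ with $u,e$ variables. Then $P_1$ is the rational function field in $\alpha=\sqrt{a_1}$ over $\kappa(u,\omega)$. The element $a_2$ is a nonsquare constant, and $p_2(a_1)=p_2(\alpha^2)$ is a separable polynomial in $\alpha$.

### The conic

Let $k$ be the function field of the conic
$$X^2-xY^2=p_1p_2\,Z^2\tag{5}$$
over $k_0(x)$. The field $k_0(x)$ is algebraically closed in $k$. So $x$ is not a square in $k$, the field $K=K_0k$ is quadratic over $k$, and $P_ik/k$ is cyclic of degree 4. Since $(x,p_1p_2)$ splits over $k$, we may put
$$Q=(x,p_1)_k\simeq(x,p_2)_k .$$

**Lemma 3.** *$Q_K$ is a division algebra.*

*Proof.* Over $K_0(x)$, the class $(x,p_i)$ has the nontrivial residue $a_i$ at $x=a_i$. So it is nonzero for $i=1,2$. Hence $(x,p_1)$ is neither $0$ nor $(x,p_1p_2)$ in $\operatorname{Br}K_0(x)$. Now apply Witt's theorem. ∎

## 3. A reciprocity law

**Proposition 4.** *There is a homomorphism $\Lambda\colon k^\times\to\mathbb Z/2$ such that:*

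*(i) $\Lambda(p_1)=1$ and $\Lambda(p_2)=\Lambda(x)=0$;*

*(ii) $\Lambda$ vanishes on all norms from $P_1k$, from $P_2k$ and from $k(\sqrt{p_2})$.*

We construct $\Lambda$ from intersection numbers on a surface.

Equation (5) defines a surface in $\mathbb P^2\times\mathbb A^1$. Near $x=\infty$, use the coordinates $x_1=1/x$, $Y_1=xY$, $Z_1=x^2Z$. The equation becomes $X^2-x_1Y_1^2=\tilde p(x_1)Z_1^2$, where $\tilde p$ is a polynomial with $\tilde p(0)=1$. The two charts glue to a projective conic bundle $S\to\mathbb P^1_{k_0}$ with function field $k$. The surface $S$ is smooth, because the discriminant has simple zeros in both charts.

Write $P=P_1$ and $\alpha=\sqrt{a_1}$, and let $\rho$ generate $\operatorname{Gal}(P/k_0)$. On $S_P$ consider the lines
$$E_0=\{x=a_1,\ X=\alpha Y\},\qquad E_l=\rho^lE_0\quad(l\in\mathbb Z/4).$$
The fiber over $a_1$ is $E_0+E_2$, and the fiber over $a_1'$ is $E_1+E_3$. Thus $E_0\cdot E_1=0$ and $E_0^2=-E_0\cdot E_2=-1$. Let $\Phi$ be the class of a fiber. For a divisor $\Delta$ on $S_P$, define
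$$\varepsilon(\Delta)=\Delta\cdot(E_0+E_1)\bmod 2 .$$
Then $\varepsilon(E_0)=1$, and $\varepsilon$ vanishes on principal divisors.

**Lemma 5.** *For every divisor $\Delta$ on $S_P$ we have $\varepsilon(\rho\Delta)=\varepsilon(\Delta)$. If $\rho^2\Delta=\Delta$, then $\varepsilon(\Delta)=0$.*

*Proof.* By (H), the fiber over $x=a_2$ consists of two lines that are conjugate over $P$. They have the same intersection number with $\Delta$, so $\Delta\cdot\Phi$ is even. Since $\rho\Delta\cdot(E_0+E_1)=\Delta\cdot(E_3+E_0)$, we get
$$\varepsilon(\rho\Delta)+\varepsilon(\Delta)\equiv2\,\Delta\cdot E_0+\Delta\cdot\Phi\equiv0\pmod 2 .$$

If $\rho^2\Delta=\Delta$, then $\Delta\cdot E_l=\Delta\cdot E_{l+2}=\frac12\Delta\cdot\Phi$ for all $l$. So $\Delta\cdot E_0=\Delta\cdot E_1$, and $\varepsilon(\Delta)=0$. ∎

**Lemma 6.** *Let $C$ be a prime divisor of $S_P$ with $\varepsilon(C)=1$, and let $\phi$ be $a_2$ or $p_2$. Then $\phi$ is a unit at $C$, and its residue is not a square in $P(C)$.*

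*Proof.* The values of $\phi$ at $x=a_1$ and at $x=a_1'$ are nonsquares in $P$. This follows from (H) and from $p_2(a_1')=\rho(p_2(a_1))$.

Suppose that $C$ lies in a fiber. Since it meets $E_0\cup E_1$, it is one of the lines $E_l$. The residue of $\phi$ is then one of the values above, and $P(C)$ is purely transcendental over $P$. The claim follows.

Suppose that $C$ dominates $\mathbb P^1$. Then $\phi$ is a unit at $C$. The number $C\cdot E_l$ is odd for $l=0$ or $l=1$. So the normalization of $C$ has a closed point of odd degree over $P$ at which $x$ takes the value $a_1$ or $a_1'$. If $\phi$ were a square in $P(C)$, its value at this point would be a square in an odd degree extension of $P$, and hence in $P$. This is a contradiction. ∎

*Proof of Proposition 4.* For a prime divisor $B$ of $S$, put $\varepsilon(B)=\varepsilon(C)$, where $C$ is any prime divisor of $S_P$ above $B$. By Lemma 5 this does not depend on $C$. Define
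$$\Lambda(f)=\sum_B\varepsilon(B)\,v_B(f)\in\mathbb Z/2 .$$

(i) The divisors of $p_1$, $p_2$ and $x$ are supported in fibers. The only $B$ in a fiber with $\varepsilon(B)=1$ is the image of $E_0$. Along it, $p_1$ has a simple zero, while $p_2$ and $x$ are units.

(ii) Suppose that $\varepsilon(B)=1$ and that $C$ lies above $B$. By Lemma 5, $\rho^2C\neq C$, so there are four distinct prime divisors above $B$. Hence for $b\in(Pk)^\times$ we have $v_B(N_{Pk/k}\,b)=\sum_{C\mid B}v_C(b)$. Summing over these $B$ gives
$$\Lambda(N_{Pk/k}\,b)=\sum_C\varepsilon(C)\,v_C(b)=\varepsilon(\operatorname{div}b)=0 .$$

Now let $f$ be a norm from $P_2k$ or from $k(\sqrt{p_2})$. Then
$$f=U^2-\phi V^2\quad\text{with } U,V\in Pk \text{ and } \phi\in\{a_2,p_2\}.$$
In the second case this is clear. In the first case, use $K\subset Pk$ and $N_{P_2k/k}(b)=N_{P_2k/K}(b\,\rho_2(b))$, where $\rho_2$ generates $\operatorname{Gal}(P_2k/k)$.

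By Lemma 6, $v_C(f)$ is even whenever $\varepsilon(C)=1$. Since $S_P\to S$ is étale, $v_C(f)=v_B(f)$ for $C$ above $B$. Hence $\Lambda(f)=0$. ∎

## 4. The involution and the similitude

Write $n=2m$ with $m\ge2$. Let $t,s_2,\dots,s_m$ be variables, put $s_1=1$, and set
$$F=k(t,s_2,\dots,s_m),\qquad L=F(\xi),\quad\xi^2=x .$$
Let $\gamma$ be the nontrivial automorphism of $L/F$.

Let $(\delta,t)_F$ be the quaternion algebra with generators $\omega,y$ and relations $\omega^2=\delta$, $y^2=t$, $y\omega=-\omega y$. Put
$$D=Q\otimes_k(\delta,t)_F .$$
Let $\theta$ be the involution of $D$ that is the canonical involution on $Q$ and fixes $\omega$ and $y$. It is the tensor product of a symplectic and an orthogonal involution, so it is symplectic.

The algebra $D$ contains $Q_K=Q\otimes_kk(\omega)$. On $Q_K$, the involution $\theta$ is the canonical involution $z\mapsto\bar z$. Conjugation by $y$ is the automorphism $z\mapsto z'$ of $Q_K$ that fixes $Q$ and sends $\omega$ to $-\omega$. We have
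$$\operatorname{Nrd}_D(y)=t^2,\qquad\operatorname{Nrd}_D(z)=N_{K/k}(z\bar z)\quad(z\in Q_K).$$

**Lemma 7.** *For $i=1,2$ there exist a pure quaternion $q_i\in Q_K$ with $q_i^2\in a_iK^{\times2}$, and an element $g_i\in D_L^\times$, such that*
$$\theta(g_i)\,q_i\,g_i=t\,q_i,\qquad\operatorname{Nrd}(g_i)=-t^2,\qquad\operatorname{Nrd}\Bigl(\frac{1+g_i^{-1}\gamma(g_i)}2\Bigr)=\frac{x^2}{p_i}.$$

*Proof.* Fix $i$ and drop it from the notation. Since $Q\simeq(x,p)_k$, we can choose $I,J\in Q$ with $I^2=x$, $J^2=p$ and $IJ=-JI$. Put
$$q=I(x+c+J),\qquad w=(x-a+J)(x-c+J)^{-1}\in K(J)^\times .$$
Then $q$ is pure. Since $p=x^2-(a+a')x+c^2$, we have
$$q^2=x\bigl((x+c)^2-p\bigr)=x^2(a+a'+2c)=x^2(a+c)^2/a .$$
Here $a+c\ne0$ by (4). So $q^2\in aK^{\times2}$, and we can choose $\eta\in Kq$ with $\eta^2=a$.

In $K(J)$ we have the identities
$$(x+c+J)(x-c+J)=x\,(2x-a-a'+2J),$$
$$(x-a+J)^2=(x-a)(2x-a-a'+2J).$$
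They give $(x-c+J)w^2=(1-a/x)(x+c+J)$. Moreover $q'=I(x-c+J)$ and $\bar wI=Iw$. Therefore
$$\theta(yw)\,q\,yw=t\,\bar wq'w=t\,I(x-c+J)w^2=t\,(1-a/x)\,q .\tag{6}$$

Next,
$$w\bar w=\frac{(x-a)^2-p}{(x-c)^2-p}=\frac{(x-a)(a'-a)}{x(a+a'-2c)} .$$
We have $N_{K/k}(a'-a)=-(a-a')^2$ and $N_{K/k}(a+a'-2c)=(a+a')^2-4c^2=(a-a')^2$. Hence
$$\operatorname{Nrd}(yw)=-t^2p/x^2 .\tag{7}$$

Finally put
$$b=1+\eta/\xi\in D_L,\qquad g=yw\,b^{-1}.$$
The element $b$ commutes with $q$ and satisfies $\theta(b)b=1-a/x$. So $\operatorname{Nrd}(b)=p/x^2$. Now (6) and (7) give the first two assertions.

Since $yw\in D$, we have $g^{-1}\gamma(g)=b\,\gamma(b)^{-1}$. Since $b+\gamma(b)=2$, it follows that $\frac12\bigl(1+g^{-1}\gamma(g)\bigr)=\gamma(b)^{-1}$. This element has reduced norm $x^2/p$. ∎

For $3\le i\le m$, let $q_i\in Q$ be a pure quaternion with $q_i^2=p_2$, and let $g_i=y$. Then $\theta(g_i)q_ig_i=tq_i$, $\operatorname{Nrd}(g_i)=t^2$ and $\gamma(g_i)=g_i$.

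Define
$$A=M_m(D),\qquad H=\operatorname{diag}(s_1q_1,\dots,s_mq_m),\qquad\sigma(z)=H^{-1}\theta(z)^{\mathsf T}H .$$
The matrix $H$ is skew-hermitian and $\theta$ is symplectic. So $\sigma$ is an orthogonal involution on $A$, which has degree $4m=2n$.

We have $\sigma(H)=-H$. By (4), $\operatorname{Nrd}_D(q_i)\in\delta k^{\times2}$ for $i=1,2$. For $i\ge3$, $\operatorname{Nrd}_D(q_i)=p_2^2$. Thus $\operatorname{Nrd}_A(H)$ is a square. Since $n$ is even, $\sigma$ has trivial discriminant.

**Proposition 8.** *The element $g=\operatorname{diag}(g_1,\dots,g_m)$ is a proper similitude of $(A,\sigma)_L$ with multiplier $t$, and*
$$\operatorname{Sn}\bigl(g^{-1}\gamma(g)\bigr)=p_1p_2\quad\text{in }L^\times/L^{\times2}.$$

*Proof.* We have $\sigma(g)g=t$ and $\operatorname{Nrd}(g)=(-t^2)^2(t^2)^{m-2}=t^n$. So $g$ is proper, and $g^{-1}\gamma(g)$ is a proper isometry. By (3) and Lemma 7, its spinor norm is the class of $x^4/(p_1p_2)$. ∎

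## 5. Spinor norms over the base field

Embed $F$ in
$$\hat F=k((t))((s_2))\cdots((s_m)).$$
This field has a Henselian valuation $v$ with value group $\mathbb Z^m$ and residue field $k$. The group $\hat F^\times$ is the direct product of $k^\times$, the group of monomials in $t,s_2,\dots,s_m$, and the group of 1-units. Extend $\Lambda$ to $\hat F^\times$ by making it zero on the last two factors. It vanishes on squares.

The algebra $D_{\hat F}$ is the iterated Laurent series ring
$$Q_K((y))((s_2))\cdots((s_m)),\qquad\text{with } yz=z'y\ \text{ for } z\in Q_K .$$
By Lemma 3 it is a division algebra. In particular $A$ has index 4.

The valuation $v$ extends to $D_{\hat F}$, with value group $\Gamma=\frac12\mathbb Z\times\mathbb Z^{m-1}$ and residue algebra $Q_K$. The involution $\theta$ preserves $v$ and induces the canonical involution on $Q_K$. The values $v(s_1),\dots,v(s_m)$ are distinct modulo $2\Gamma$.

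**Proposition 9.** *For every $r\in\mathrm O^+(A,\sigma)(\hat F)$ we have $\Lambda(\operatorname{Sn}r)=0$.*

*Proof.* **Step 1: the shape of $r$.** Write $r=(r_{il})$. The diagonal entries of the equation $\theta(r)^{\mathsf T}Hr=H$ are
$$\sum_is_i\,\theta(r_{il})\,q_i\,r_{il}=s_lq_l .$$
A nonzero term on the left has value $2v(r_{il})+v(s_i)$. These values are distinct modulo $2\Gamma$. So the smallest one equals $v(s_l)$, and it occurs only for $i=l$. Hence
$$v(r_{ll})=0,\qquad2v(r_{il})+v(s_i)-v(s_l)>0\quad(i\ne l),\tag{8}$$
and the residue $d_l\in Q_K$ of $r_{ll}$ satisfies $\bar d_lq_ld_l=q_l$.

Taking reduced norms gives $d_l\bar d_l=\pm1$. Suppose that the sign is $-1$. Then $d_l$ anticommutes with $q_l$, so $d_l$ is pure and $d_l^2=-d_l\bar d_l=1$. This is impossible in the division algebra $Q_K$. Hence $d_l\bar d_l=1$ and $d_l$ commutes with $q_l$. That is, $d_l$ lies in the norm-one group of $K(q_l)/K$.

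**Step 2: the diagonal part.** The element $d=\operatorname{diag}(d_1,\dots,d_m)$ is a proper isometry. If no $d_l$ equals $-1$, then (3) gives
$$\operatorname{Sn}(d)=\prod_lN_{K(q_l)/k}\Bigl(\frac{1+d_l}2\Bigr).$$
We have $K(q_1)\simeq P_1k$ and $K(q_2)\simeq P_2k$, and $K(q_l)$ contains $k(\sqrt{p_2})$ for $l\ge3$. So $\Lambda(\operatorname{Sn}d)=0$ by Proposition 4(ii).

The norm-one groups are infinite. So in general $d$ is a product of two diagonal isometries of this kind with no entry $-1$, and the same conclusion holds.

**Step 3: the remaining part.** Put $r_1=d^{-1}r$. By (8), we have $\frac12(1+r_1)=1+R$, where
$$2v(R_{il})+v(s_i)-v(s_l)>0\quad\text{for all } i,l .$$
A step of Gaussian elimination replaces $R_{il}$ by $R_{il}-R_{i1}(1+R_{11})^{-1}R_{1l}$ for $i,l>1$. This preserves the inequalities. By induction, $1+R$ is invertible, and its reduced norm is a product of reduced norms of 1-units of $D_{\hat F}$.

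By Hensel's lemma, each such 1-unit is a square in the field it generates over $\hat F$. So $\operatorname{Sn}(r_1)=1$ by (3). Therefore $\Lambda(\operatorname{Sn}r)=\Lambda(\operatorname{Sn}d)=0$. ∎

## 6. Proof of Theorem 1

Choose $k_0$ as in §2, and put $G=\mathrm{PGO}^+(A,\sigma)$ and $\tilde G=\mathrm{Spin}(A,\sigma)$.

Since $n$ is even and the discriminant is trivial, the center $\mu$ of $\tilde G$ is isomorphic to $\mu_2\times\mu_2$. Choose the isomorphism so that the first projection is the natural map from $\mu$ onto the center of $\mathrm O^+(A,\sigma)$. The second factor is then the kernel of $\tilde G\to\mathrm O^+(A,\sigma)$. For every field $M\supset F$ we get a homomorphism
$$\partial=(\partial_1,\partial_2)\colon G(M)\to M^\times/M^{\times2}\times M^\times/M^{\times2}.$$

By functoriality, $\partial_1$ is the connecting map of $\mathrm O^+(A,\sigma)\to G$. So it is the multiplier map, and its kernel is the image of $\mathrm O^+(A,\sigma)(M)$. On that image, $\partial_2$ is the spinor norm. Proposition 9 therefore says:
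$$\text{if } h\in G(\hat F)\text{ and }\partial_1(h)=1,\text{ then }\Lambda(\partial_2h)=0 .\tag{9}$$

**(a)** Let $g$ be the similitude of Proposition 8. Write $\partial(g)=(t,\nu)$ with $\nu\in L^\times$, and put $f=N_{L/F}(\nu)$. Then
$$\operatorname{cor}_{L/F}\partial(g)=(t^2,f)=(1,f).$$
The map $\partial$ is a homomorphism and commutes with $\gamma$. So in $L^\times/L^{\times2}$ we have
$$f=\nu^{-1}\gamma(\nu)=\partial_2\bigl(g^{-1}\gamma(g)\bigr)=p_1p_2 .$$
Hence $f$ is $p_1p_2$ or $xp_1p_2$ modulo $F^{\times2}$. In both cases, Proposition 4(i) gives
$$\Lambda(f)=1 .\tag{10}$$
By (9), the class $(1,f)$ does not lie in $\partial G(\hat F)$. So it does not lie in $\partial G(F)$, and (2) fails.

**(b)** The extended Clifford group is isomorphic to $\Omega=(\tilde G\times\mathbb G_m^2)/\mu$. Its abelianization map is
$$\chi=(\chi_1,\chi_2)\colon\Omega\to\mathbb G_m^2,\qquad(h,z_1,z_2)\mapsto(z_1^2,z_2^2),$$
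with kernel $\tilde G$.

An element of $(M^\times)^2$ lies in $\chi(\Omega(M))$ exactly when its class in $H^1(M,\mu)$ becomes trivial in $H^1(M,\tilde G)$. This means that its class lies in $\partial G(M)$. Thus $(t,\nu)\in\chi(\Omega(L))$, while its norm $(t^2,f)$ is not in $\chi(\Omega(F))$.

**(c)** Let $F_1=F(\sqrt{-t})$ and $F_2=F(\sqrt{-tx})$. Define
$$G'=\bigl\{(h,w_1,w_2)\in\Omega\times R_{F_1/F}\mathbb G_m\times R_{F_2/F}\mathbb G_m\ :\ \chi_1(h)=N(w_1)=N(w_2)\bigr\}.$$
This is a central extension of $\Omega$ by a product of two norm-one tori. So it is connected and reductive of type $D_n$. Let $\chi'\colon G'\to\mathbb G_m$ be the character $\chi'(h,w_1,w_2)=\chi_2(h)$.

Over $L$ we have $t=N(\sqrt{-t})=N(\sqrt{-tx}/\xi)$. Hence $\nu\in\chi'(G'(L))$.

Now let $(h,w_1,w_2)\in G'(F)$. The two terms of $U^2+tV^2$ cannot have the same finite value, so the class of $N(w_1)$ in $\hat F^\times/\hat F^{\times2}$ is $1$ or $t$. Likewise, the class of $N(w_2)$ is $1$ or $tx$. The three classes $1,t,tx$ are distinct, because $x$ is not a square in $k$. So $\chi_1(h)$ is a square in $\hat F$, and (9) gives $\Lambda(\chi_2(h))=0$.

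By (10), $N_{L/F}(\nu)=f$ is not in $\chi'(G'(F))$.

The explicit example in Theorem 1 is the case $k_0=\mathbb Q$, $u=1$, $e=-1$, $m=2$. ∎

## 7. Proof of Theorem 2

We deform the example of Theorem 1 to a generic outer form. We use the theorem of Fedorov and Panin [FP]: *a torsor under a reductive group scheme over a regular local ring containing an infinite field is trivial if it is trivial over the fraction field.*

Keep $F,L,G,\tilde G,g$ as in §6. Since $G$ is of inner type, $\operatorname{Aut}(G)/G$ is a constant group. It is $S_3$ if $n=4$ and $\mathbb Z/2$ otherwise. Let $\Theta$ be a subgroup of it, and let $G_\Theta\subset\operatorname{Aut}(G)$ be its preimage.

Embed $G_\Theta$ in some $\mathrm{GL}_N$, and put $\mathcal U=\mathrm{GL}_N/G_\Theta$. Twisting $\tilde G\to G$ by the $G_\Theta$-torsor $\mathrm{GL}_N\to\mathcal U$ gives an isogeny $\tilde{\mathcal G}\to\mathcal G$ of semisimple group schemes over $\mathcal U$, with finite étale kernel $\mathcal Z$. Its fiber at the base point of $\mathcal U$ is $\tilde G\to G$.

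Let $W=R_{\mathcal U_L/\mathcal U}(\mathcal G_L)$. The map $W\to\mathcal U$ is smooth with geometrically connected fibers. So $W$ is a smooth geometrically integral $F$-variety, and $F(\mathcal U)$ is algebraically closed in $F(W)$.

The Galois action on the Dynkin diagram of $\mathcal G$ is given by the connected $\Theta$-cover $\mathrm{GL}_N/G\to\mathcal U$. Hence, over $F(W)$, this action has image $\Theta$. Suitable choices of $\Theta$ give all the types in the theorem.

The element $g$ defines a point $w_0\in W(F)$ above the base point. The tautological section $\mathbf g\in\mathcal G(W_L)$ specializes to $g$ at $w_0$. Put
$$\zeta=\operatorname{cor}_{W_L/W}\partial(\mathbf g)\in H^1_{\text{ét}}(W,\mathcal Z).$$

Suppose that (2) holds for $\mathcal G_{F(W)}$ and the quadratic extension $L(W)/F(W)$. Then the $\tilde{\mathcal G}$-torsor induced by $\zeta$ is trivial over $F(W)$. By [FP] it is trivial over the local ring $\mathcal O_{W,w_0}$, and hence at $w_0$. This says that $\operatorname{cor}_{L/F}\partial(g)\in\partial G(F)$, which contradicts §6(a). ∎
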